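\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb CP}\newcommand{\om}{\omega}
\newcommand{\Symp}{\mathrm{Symp}}\newcommand{\Ham}{\mathrm{Ham}}\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\U}{\mathrm U}\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Ext}{\mathrm{Ext}}\newcommand{\hd}{\mathrm{hd}}
\newcommand{\Xx}{\mathcal X}\newcommand{\Ll}{\mathcal L}\newcommand{\Mm}{\mathcal M}
\newcommand{\Cc}{\mathcal C}\newcommand{\Dd}{\mathcal D}\newcommand{\Kk}{\mathcal K}\newcommand{\jj}{\mathcal J}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Finite dimensionality and torus actions]{Finite dimensionality and torus actions for symplectomorphism groups of rational and ruled surfaces}
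\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The topology of the symplectomorphism group of a rational or ruled surface is understood only for special symplectic forms. We prove three structure theorems valid for all such surfaces and all forms. The classifying space of the homologically trivial symplectomorphisms fixing a frame is homotopy equivalent to a finite dimensional complex. A rational characteristic class of Hamiltonian fibrations is nilpotent if and only if it vanishes on every Hamiltonian circle action. The rational homotopy Lie algebra of the Hamiltonian group is either finite dimensional or grows at least exponentially. The proofs resolve the singularities of an ample $J$--holomorphic divisor over the whole space of almost complex structures at once.
\end{abstract}

\maketitle

\section{Introduction}

Gromov \cite{Gr} showed that the symplectomorphism groups of $\CP^2$ and of the monotone $S^2\times S^2$ retract onto their isometry groups. Comparable descriptions now exist for rational ruled surfaces \cite{AM,AGK}, their one point blow-ups \cite{ALP}, monotone blow-ups of $\CP^2$ at up to five points \cite{Ev}, and blow-ups at few balls or at balls of small total capacity \cite{AKP1,AKP2}. Further out, there is a stability theorem for $\chi\le12$ \cite{ALLP}, and a computation of the Torelli group for most forms with $c_1\cdot\om>0$ \cite{LLW}.

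K\k{e}dra \cite{Ke} observed that the cohomology ring of the group tends to be infinitely generated. This led Anjos and Pinsonnault \cite{AP} to compute the homotopy Lie algebra instead, for the $3$--fold blow-up of $\CP^2$ (see also \cite{AE}). They found that it is usually infinite dimensional, and yet the classifying space is assembled from finitely many tori. One would like to know how much of this picture is general. The existing computations start from a list of the possible negative curves, all of them embedded spheres. For a general form these curves can have positive genus and complicated singularities, and no list is available. Tori of square $-1$ already produce new mapping classes \cite{ShS}.

In this paper $(X,\om)$ is any rational or ruled symplectic $4$--manifold, that is, $\CP^2$, an $S^2$--bundle over a closed surface, or a blow-up of these. There is no restriction on the form or on the number of blow-ups. Let $\Symp_h(X,\om)$ be the group of symplectomorphisms acting trivially on $H_2(X;\Z)$, and let $G_p$ be the subgroup that fixes a point $p$ and acts trivially on $T_pX$.

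\begin{thm}\label{main}
The space $BG_p$ has the homotopy type of a finite dimensional CW complex.
\end{thm}

This is a symplectic counterpart of the finite dimensionality of the moduli spaces of bordered surfaces and of $3$--manifolds with boundary \cite{HM,BBS}. The smooth analogue fails even for the $4$--ball \cite{Wat}. The next result, modelled on Quillen's theorem \cite{Qu}, says in what sense torus actions account for the topology in general.

\begin{thm}\label{quillen}
Let $G=\Ham(X,\om)$, or let $X$ be rational and $G=\Symp_h(X,\om)$.
\begin{enumerate}
\item A class of positive degree in $H^*(BG;\Q)$ is nilpotent if and only if it restricts to zero on $BS^1$ for every Hamiltonian circle action.
\item If there is no nontrivial Hamiltonian circle action, then $H^k(BG;\Q)=0$ for all large $k$.
\item If $X$ is rational, the ring $H^*(B\Symp_h;\Q)$ modulo nilpotents is finitely generated. Its Krull dimension is the largest dimension of a torus in $\Ham(X,\om)$.
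\end{enumerate}
\end{thm}

For example, (2) applies to $\CP^2$ blown up at $n$ balls of capacity $1/m$, for all integers $3\le m<n<m^2$ \cite{KK}. For the homotopy Lie algebra we obtain the following.

\begin{thm}\label{lie}
There is a simply connected space $Q$, with rational homology concentrated in finitely many degrees, and a map $Q\to B\Ham(X,\om)$ inducing isomorphisms on rational homotopy in all large degrees. Consequently, for the Lie algebra $\pi_*=\pi_*(\Ham(X,\om))\otimes\Q$:
\begin{enumerate}
\item either $\pi_*$ is finite dimensional, or there is $c>1$ with $\sum_{i\le k}\dim\pi_i\ge c^k$ for all large $k$;
\item if each $\pi_i$ is finite dimensional, so is every solvable ideal of $\pi_*$.
\end{enumerate}
\end{thm}

\begin{cor}\label{balls}
For any number of balls of any capacities, the space of symplectic embeddings of their disjoint union into $\CP^2$ has the homotopy type of a finite dimensional CW complex.
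\end{cor}

The corresponding statement for $S^2\times S^2$ is false already for one ball \cite{AL}.

\begin{remark}
We never classify negative curves. Instead we use the curves in one ample class, which exist for every $J$ and form a family of nonzero degree. We stratify that family, including its singular and nonreduced members, and blow up until each stratum parametrizes normal crossing configurations in good position with respect to a ruling. Such strata are governed by mapping class groups of surfaces. The method bounds dimensions but does not count cells: we do not claim finite type, nor do we decide which alternative of Theorem \ref{lie} holds for a given form.
\end{remark}

{\bf Organization of the paper:} Section \ref{s2} collects the facts about $J$--holomorphic curves. Section \ref{s3} reduces the problem to finitely many terminal strata, and Section \ref{s4} determines their homotopy type. The results above are proved in Section \ref{s5}. Appendix \ref{appA} contains the inflation argument, and Appendix \ref{appB} the two lemmas that make almost complex structures locally integrable.

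\section{Symplectic forms and structure of $J$--holomorphic curves}\label{s2}

By Gromov's theorem we may assume $X\ne\CP^2$. We identify $H^2$ with $H_2$, and write $u=[\om]$, $K$ for the canonical class and $g$ for the genus of the base of the ruling. A \emph{curve} is the image of a simple $J$--holomorphic map from a closed connected surface. A \emph{cycle} is a sum of curves with positive multiplicities. Put
\[g_v(C)=1+\tfrac12(C^2+K\cdot C),\qquad I(C)=C^2-K\cdot C.\]
A curve has $g_v(C)\ge0$. Its Fredholm index is even and satisfies $\ind(C)\le I(C)$, with equality exactly when the curve is embedded.

\subsection{The moduli space of almost complex structures}

\begin{lemma}\label{cone}
Let $u,v$ lie in the same component of $\{a^2>0\}$. Among the integral classes with $g_v(C)\ge0$, only finitely many satisfy $u\cdot C\le0<v\cdot C$, and there is $\delta>0$ such that $|u\cdot C|\ge\delta|C|$ whenever $u\cdot C\neq0$.
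\end{lemma}
\begin{proof}
Since $b^+=1$, we have $C^2\le-c|C|^2$ on a conical neighbourhood of the union of the hyperplanes $w^\perp$, $w\in[u,v]$. As $C^2\ge-2-K\cdot C$, this neighbourhood contains only finitely many of our classes.
\end{proof}

Let $W=W(X,u)$ be the space of triples $(Y,J,\varphi)$ of the following kind. Here $Y$ is a submanifold of Hilbert space and $J$ is a tamed almost complex structure on $Y$. The marking $\varphi:H_2(Y)\to H_2(X)$ is induced by a diffeomorphism taking a taming form into the deformation class of $\om$. Finally, \emph{$u$ is positive on every $J$--curve}. This last condition is $C^0$--open, by Lemma \ref{cone} and Gromov compactness. Let $\Xx\to W$ be the universal bundle.

Let $W^t\subset W$ be the open set where $J$ is tamed by a form in the class $u$ itself. Adding such a form to the data, and then forgetting $J$, shows that $B\Symp_h(X,\om)$ is a component of $W^t$; this is the framework of Kronheimer and McDuff \cite{Kr,McD3}.

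\begin{prop}\label{stab}
For every open $O\subset W$, the inclusion $O\cap W^t\to O$ is a weak equivalence.
\end{prop}

The proof is in Appendix \ref{appA}. It is a homotopical form of the Nakai--Moishezon criterion studied by Zhang \cite{Zh}.

\subsection{The ruling}

If $g>0$, let $F$ be the fibre class. For $S^2\times S^2$, let $F$ be a factor of least area. Otherwise, after rescaling, choose a reduced basis \cite{LL3}: $u=H-\sum c_iV_i$ with $c_1\ge c_2\ge\dots$ and $c_1+c_2+c_3\le1$, missing $c_i$ being zero. Then put $F=H-V_1$. In all cases $F^\perp$ has a basis $F,E_1,\dots,E_m$, where the $E_i$ are orthogonal exceptional classes with $0<u\cdot E_i<u\cdot F$.

\begin{lemma}\label{nef}
For every point of $W$, the class $F$ is represented by an embedded sphere. Hence $F\cdot C\geq0$ for every curve $C$.
\end{lemma}
\begin{proof}
There is a genus zero stable map in class $F$ through every point. Simple spheres with $-K\cdot C\le1$ cover a null set: their generalized normal bundle has negative degree, so all their infinitesimal deformations are tangential \cite{We}, and Sard's theorem applies in a finite dimensional reduction. Thus the component through a generic point covers a curve $C$ with $-K\cdot C\ge2$. Then $C^2\ge0$, so $C$ meets all cycles nonnegatively. It suffices to show that $u\cdot C\ge u\cdot F$.

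For $S^2\times S^2$ this is clear. If $g>0$, then $C\cdot F=0$, so $C$ is a multiple of $F$. Otherwise write $C=dH-\sum m_iV_i$. Exceptional classes are represented by cycles, so $m_i\ge0$ and $m_1+m_2\le d$. Also $\sum m_i\le3d-2$ and $d\ge1$. Therefore $\sum m_ic_i\le(3d-2)c_3+d(c_1-c_3)$, and
\[u\cdot C\ge d(1-c_1-2c_3)+2c_3\ge1-c_1.\qedhere\]
\end{proof}

The following facts use only that $F$ is nonnegative on curves, and so will also apply on later blow-ups. We call the stable curves in class $F$ \emph{fibres}. By positivity of intersections they partition the manifold. A curve is either a component of a fibre (\emph{vertical}) or has $F\cdot C>0$ (\emph{horizontal}). By Zariski's lemma, the only linear relations among vertical curves are those equating two fibres. By automatic transversality, the irreducible fibres form a smooth $S^2$--bundle.

\begin{lemma}[cf.\ \cite{LZ}]\label{tree}
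Every vertical cycle $\Theta$ has $g_v(\Theta)\le0$. In particular, each fibre is a tree of embedded spheres with normal crossings.
\end{lemma}
\begin{proof}
Write $\Theta=-bF+\sum n_iE_i$. If $g_v(\Theta)\ge1$, then $\sum n_i(n_i+1)\le2b$. So the positive $n_i$ sum to at most $b$, which gives $u\cdot\Theta\le0$, a contradiction.
\end{proof}

\subsection{Large classes and small blow-ups}

Let $A=ku+r$ be an integral class, with $r$ in a fixed bounded set and $k$ large. By Lemma \ref{cone}, $A-K$ is positive on all curves, for all points of $W$. Also $A^2>0$ and $I(A)>0$. Since $K-A$ has no cycle, Taubes' theorem and the wall-crossing formula \cite{Ta,LL1,LL2} give
\begin{equation}\label{gr}
\Gr(A)=\pm(A\cdot F+1)^g .
\end{equation}

\begin{lemma}\label{index}
If a cycle $\sum m_iC_i$ in class $A$ is not a single embedded curve, then $\sum_i\max(\ind(C_i),0)\le I(A)-2$.
\end{lemma}
\begin{proof}
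Let $\Pi$ be the sum of the $C_i$ of positive index, each taken once. These curves have nonnegative square. Put $\Theta=A-\Pi$. Then
\[I(A)-I(\Pi)=(A-K)\cdot\Theta+\Pi\cdot\Theta,\]
which is positive unless $\Theta=0$. The sum in the statement is at most $I(\Pi)$, with equality only if the curves in $\Pi$ are embedded and disjoint. Two or more disjoint curves of nonnegative square have a sum of square zero, whereas $A^2>0$. All the numbers involved are even, so the claim follows.
\end{proof}

Let $X'$ be the blow-up of $X$ at $k$ points, with exceptional classes $e_j$. Put $u'=u-\epsilon\sum e_j$, where $\epsilon>0$ is small.

\begin{lemma}\label{small}
A tamed structure on $X'$ lies in $W(X',u')$ if and only if each $e_j$ is represented by an embedded sphere and $u$ is positive on all other curves.
\end{lemma}
\begin{proof}
If $C'=C-\sum m_je_j$ has $g_v(C')\geq0$, then $g_v(C)\ge0$ and $|m_j|\le c(|C|+1)$. If $u\cdot C\ne0$, Lemma \ref{cone} shows that $u'\cdot C'$ has the sign of $u\cdot C$ and modulus greater than $\epsilon$. If $u\cdot C=0$, then $u'\cdot C'=-\epsilon\sum m_j$. So on $W(X',u')$ every curve has area at least $\epsilon$, and the cycles in the classes $e_j$ are irreducible. When they are irreducible, any other curve has all $m_j\ge0$, and then $u'\cdot C'>0$ is equivalent to $u\cdot C>0$.
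\end{proof}

\section{Homotopy decomposition}\label{s3}

\subsection{Conventions}

A \emph{coefficient system} on $W$ is a bounded below complex of sheaves $\Ll$ with locally constant cohomology. These can be transported along weak equivalences. Our example is $\Ll=Rq_*L$, where $q:P\to W$ is a fibre bundle and $L$ is a local system on $P$. We write $\Ll^\pm$ for any twist of $\Ll$ by a local system with fibre $\Z$.

Proper base change and Verdier duality hold for separated, locally proper maps with fibres of bounded dimension, over an arbitrary base \cite{ScS}. All our spaces of curves $f:Z\to W$ are of this kind, and we set
\[h^*(Z;\Ll)=\Ext^*(Rf_!\Z,\Ll).\]
For a locally closed subset of $W$, this is cohomology with supports. We say that $Z$ \emph{reduces to} $Z_1,\dots,Z_s$ if $h^*(Z;\Ll)$ is obtained from the groups $h^*(Z_a;\Ll^\pm)$ by finitely many shifts and long exact sequences, naturally in $\Ll$. We use four formal properties.

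\begin{enumerate}
\item[(H1)] A space reduces to any closed subset together with its complement.
\item[(H2)] If $Z$ is locally a submanifold of codimension $b$ in $W\times\R^a$, then $f^!\Ll=f^*\Ll^\pm[\iota]$, where $\iota=a-b$. Thus $h^*(Z;\Ll)=H^{*+\iota}(Z;f^*\Ll^\pm)$. This applies to bundles of manifolds. By finite dimensional reduction, it also applies to the universal moduli space of tuples of distinct curves of given classes and geometric genera, with $\iota=\sum\ind(C_i)$.
\item[(H3)] Let $Z_1\subset Z\times_W\Xx$ be closed and surject onto $Z$, with fibres of bounded finite cardinality. Then $Z$ reduces to the spaces $Z_k$, $k\ge1$, of unordered $k$--tuples of distinct points in one fibre of $Z_1\to Z$. Indeed, as in Vassiliev's method \cite{Va}, the alternating cochains on the fibres resolve the constant sheaf of $Z$, and the terms are the proper direct images of the sign systems on the $Z_k$.
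\item[(H4)] Let $i:W_1\to W_2$ be a map of locally contractible metrizable spaces such that $i^{-1}(O)\to O$ is a weak equivalence for every open $O$. Then pulling back along $i$ does not change $h^*$. This follows from $Ri_*i^*\Ll=\Ll$, adjunction and base change.
\end{enumerate}

\subsection{Patterns}

A \emph{pattern} is a finite family $\tau=(C_i)$ of homology classes. Let $Z(\tau)$ be the space of points of $W$ together with distinct curves $D_i$ in the classes $C_i$. Write $D=\bigcup D_i=D_v\cup D_h$ for the decomposition into vertical and horizontal parts. Let $Z^s(\tau)$ be the open set where $D_h$ is smooth, that is, a disjoint union of embedded curves.

Marked points will be unordered. We therefore allow $W$ and $Z(\tau)$ to be divided by a finite group that relabels curves and newly created exceptional classes. These actions on $Z(\tau)$ are free and our constructions are equivariant, so we omit the groups from the notation.

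\begin{prop}\label{blowup}
Let $\Cc_k\to W$ be the bundle of $k$--tuples of distinct points in the fibres of $\Xx$. Blowing up gives a weak equivalence $\Cc_k\simeq W(X',u')$.

Let $Z'\subset Z(\tau)\times_W\Cc_k$ be the locus where each $D_i$ has a prescribed multiplicity at each point. Let $\tau'$ consist of the classes of the proper transforms and the $e_j$. Then $h^*(Z';\Ll)=h^*(Z(\tau');\Ll)$ up to a shift. The same holds with $Z^s$ in place of $Z$. One may also require two smooth branches to be tangent at the $j$th point; this corresponds to their transforms meeting on $e_j$.
\end{prop}

The proof is in Appendix \ref{appB}. Call a pattern with $Z(\tau)\ne\emptyset$ \emph{admissible} if:
\begin{enumerate}
\item[(P1)] $D_v$ is a union of whole fibres, and its components span $F^\perp\otimes\Q$;
\item[(P2)] $u-\eta F$ is a nonnegative combination of the $C_i$ for some $\eta>0$.
\end{enumerate}
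These are conditions on the classes alone. By (P1), $F$ is nonnegative on curves and $D_v$ contains all reducible fibres. By (P2), $D_h\neq\emptyset$, and for \emph{any} tamed $J$ having curves in the classes $C_i$, the class $u$ is positive on all curves. So the area condition in the definition of $W$ is automatic on $Z(\tau)$.

An admissible pattern is \emph{separated} if $D_h\cdot V\le1$ for each component $V$ of $D_v$, and no two intersecting components of $D_v$ both meet $D_h$. On $Z^s(\tau)$ the curve $D$ is then connected with normal crossings, and two components meet at most once.

In that case let $B^\circ$ be the base of the $S^2$--bundle formed by the fibres not in $D_v$, and let $d=D_h\cdot F$. By positivity of intersections, $D_h\setminus D_v\to B^\circ$ is a proper branched covering of degree $d$. Its total ramification
\[R=d\,\chi(B^\circ)-\chi(D_h\setminus D_v)\]
is finite and depends only on $\tau$. If $R=0$, we call $Z^s(\tau)$ \emph{terminal}.

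\begin{prop}\label{devissage}
If $\tau$ is admissible, $Z(\tau)$ reduces to finitely many terminal spaces on iterated blow-ups of $X$.
\end{prop}
\begin{proof}
We repeatedly apply the following operation to a set $Z_1$ as in (H3). Stratify each $Z_k$ according to which points lie on $D_v$, which lie on a common fibre, and the multiplicities of the $D_i$ at the points. These data are semicontinuous, so (H1) applies. On each stratum the fibres through the points off $D_v$ vary continuously, and we add them to the pattern. Then we blow up, using Proposition \ref{blowup}. All centres lie on $D_v$, so each $F-e_j$ is a nonnegative combination of the new classes. Hence the new pattern is admissible when $k\epsilon<\eta$.

{\it Step 1: smoothing $D_h$.} Consider the nonnegative integer
\[\sum_i g_v(C_i)+\sum_{i<j}C_i\cdot C_j,\]
the sums being over horizontal classes. It bounds the number of singular points of $D_h$. Apply the operation to the closed set $Z(\tau)\setminus Z^s(\tau)$, marking the singular points of $D_h$. A centre of multiplicity $\nu\ge2$ lowers the integer by $\binom\nu2$. By induction, $Z(\tau)$ reduces to spaces $Z^s(\tau')$.

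{\it Step 2: separating.} Call the present vertical curves, and their later proper transforms, \emph{old}. As long as $D_h$ has positive intersection number with their union, apply the operation to the points of intersection. Each application lowers that number. Since $D_h$ is smooth, a new exceptional curve meets it exactly once, and a blow-up at that point makes them disjoint. So $D_h$ never meets two adjacent new curves, and we end with separated patterns.

{\it Step 3: removing ramification.} Suppose $\tau$ is separated with $R>0$. The local contributions to $R$ are conserved under perturbation and their total is constant. So the ramification points form a closed set $Z_1$ as in (H3). Apply the operation, carrying along the tangency of $D_h$ with the added fibres. After the blow-up, $D_h$, the fibre and $e_j$ pass through a common point, which is unique. Blow up these points too, again by Proposition \ref{blowup}. We obtain full spaces $Z^s(\tau')$, and repeat Step 2.

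The second blow-up creates a component of multiplicity two in each added fibre. Hence $D_h$ ends up meeting such a fibre in fewer than $d$ points, and $R$ has decreased. We conclude by induction on $R$.
\end{proof}

\subsection{Domination by an ample divisor}

\begin{prop}\label{dominate}
Suppose $b_2(X)\ge3$, and let $E$ be an exceptional class that is represented by a sphere at every point of $W$. There is a space $\Mm\to W$ with the following properties.
\begin{enumerate}
\item $\Mm$ reduces to finitely many terminal spaces, in each of which the proper transform of $E$ is a component of $D$.
\item If $q:P\to W$ is a bundle such that $q^*\Xx$ has a section, then $H^*(P;L)$ is a direct summand of $h^*(\Mm;Rq_*L)$, naturally in $L$.
\end{enumerate}
\end{prop}
\begin{proof}
Normalize $u\cdot F=1$. For each large integer $k$ there is an integral class $A$ with
\begin{equation}\label{support}
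ku=A+\beta F+\sum\theta_i(F-E_i),\qquad 1\le\beta<2,\quad0\le\theta_i<1 .
\end{equation}
Let $\Mm_A$ be the space of points of $W$ together with a cycle in class $A$, topologized as a current. It is proper over $W$. Let $\Mm$ be the disjoint union of the spaces $\Mm_A$ for two consecutive values of $k$.

(1) Each of the classes $E_i$ and $F-E_i$ is represented by exactly one cycle, because it is vertical and has area less than that of a fibre. Adjoin these cycles and the sphere $E$ to the cycle in class $A$. Stratify by the classes and multiplicities of the components; there are finitely many types by Lemma \ref{cone}. Each stratum is a space $Z(\tau)$. The pattern satisfies (P1) by construction and (P2) by \eqref{support}. Now apply Proposition \ref{devissage}.

(2) Put $n=I(A)/2$. Let $\Mm_A^n$ be the space of cycles with $n$ ordered points on their support. It has a proper map $f$ to the fibre power $\Xx^n$. On the open part where the cycle is a single embedded curve, $f$ is a Fredholm map of index zero with its standard orientation. By (H2), this gives a trace morphism from the proper direct image of $\Z$ on that part to $\Z$.

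Stratify the remaining cycles by decomposition type and geometric genera. By Lemma \ref{index}, each stratum satisfies (H2) over $W$ with $\iota\le2n-2$. The marked points add compact fibres of dimension $2n$, while $\Xx^n\to W$ has fibres of dimension $4n$. So the contribution of each stratum to $\Ext^j_{\Xx^n}(Rf_*\Z,\Z)$ vanishes for $j<2n-\iota$, and in particular for $j<2$. The trace therefore extends to a morphism $Rf_*\Z\to\Z$.

The composite $\Z\to Rf_*\Z\to\Z$ is a locally constant function. At a generic point all cycles are embedded, so its value is $\Gr(A)$. Now pull back along the map $P\to\Xx^n$ given by the section, repeated $n$ times. The first arrow factors through the direct image of $\Z$ from $\Mm_A\times_WP$. By \eqref{gr}, our two values of $\Gr(A)$ are coprime. So $\Z_P$ is a retract of the direct image of $\Z$ from $\Mm\times_WP$. Apply $\Ext^*(-,L)$.
\end{proof}

\section{Homotopy type of the terminal strata}\label{s4}

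Write $\hd(T)\le N$ if $H_k(T;L)=0$ for all $k>N$ and all local systems $L$. Such a bound passes to covering spaces, and the bounds add in fibrations. Below, $N$ denotes constants that depend only on the pattern.

Fix a terminal space $S$, on a blow-up $(X',u')$. Normal crossing pairs are locally trivial in families. So, by (P2), $S$ is a union of homotopy quotients $\jj(D)_{h\Dd}$. Here $\jj(D)$ is the space of all tamed structures in the given deformation class that make $D$ holomorphic. The group $\Dd$ consists of the diffeomorphisms of $(X',D)$ that respect the labels, up to the allowed relabellings.

\subsection{Finite dimensionality}

Let $\Dd_v\subset\Dd$ consist of the diffeomorphisms equal to the identity near $D_v$.

\begin{lemma}\label{fibre}
The components of $\Phi=\jj(D)_{h\Dd_v}$ are aspherical, and $\hd(\Phi)\le N$.
\end{lemma}
\begin{proof}
Identify a neighbourhood of $D_v$ with a plumbing of holomorphic line bundles, in which the branches of $D_h$ are fibres of these bundles. Call the resulting complex structure $J_0$. By Lemma \ref{standard}, every compact family in $\Phi$ deforms into the subspace $\Phi_0$ where $J=J_0$ near $D_v$. So it is enough to treat $\Phi_0$.

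A reducible fibre contains a $(-1)$--sphere, since $K\cdot F<0$. Applying Lemma \ref{tree} to total transforms, we can keep contracting until we reach a smooth rational curve of square zero. Hence near $D_v$ the fibres are those of a holomorphic map. Thus each $J$ in $\Phi_0$ determines a smooth map $\pi:X'\to B$ to a closed surface. Away from $D_v$ it is an $S^2$--bundle, and $D_h$ is positively transverse to its fibres because $R=0$.

Conversely, consider any deformation of such a $\pi$ that is fixed near $D_v$. The structures that equal $J_0$ near $D_v$ and make the fibres and $D_h$ holomorphic form a contractible set. All of them are tamed, by the Thurston--Gompf construction \cite[Theorem 3.1]{Go}: near $D_v$ use the original taming form, and near the other fibres use area forms. So each component of $\Phi_0$ is the classifying space of the group of automorphisms of $(X',D,\pi)$ that are the identity near $D_v$.

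That group fibres over a union of components of the diffeomorphism group of the compact surface $\overline{B^\circ}$, relative to its nonempty boundary. The kernel consists of sections, trivial on the boundary, of a bundle of groups $\mathrm{Diff}^+(S^2,d\text{ points})$. The identity component of the latter is contractible if $d\ge3$, and is equivalent to $S^1$ otherwise. So the kernel has contractible components, and its $\pi_0$ is trivial or a twisted group $H^1(\overline{B^\circ},\partial;\Z)$, which is a lattice. Diffeomorphism groups of bordered surfaces have contractible components, and their mapping class groups have finite cohomological dimension \cite{ES}. The lemma follows.
\end{proof}

Let $S^x\to S$ be the bundle whose fibre is the set of choices of a node $x$ of $D$, an ordering of its branches, and a trivialization of both tangent lines.

\begin{lemma}\label{node}
The components of $S^x$ are aspherical, and $\hd(S^x)\le N$.
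\end{lemma}
\begin{proof}
Let $\Aut(D)$ be the group of automorphisms of the components of $D$ and their normal bundles, subject to matching tangent and normal actions at the nodes. By uniqueness of tubular neighbourhoods, $\Dd\to\Aut(D)$ is a fibration over a union of components. Its kernel is equivalent to the group $\Dd_0$ of diffeomorphisms equal to the identity near $D$. So $S^x$ fibres over coverings of $B\Aut(D,x)$ with fibres $\jj(D)_{h\Dd_0}$, where $\Aut(D,x)$ is the subgroup acting trivially on $T_xX'$.

Up to homotopy, $\Dd_v/\Dd_0$ consists of automorphisms of $D_h$ and its normal bundle that are trivial at the nodes. This group has contractible components. Hence $\jj(D)_{h\Dd_0}$ is a covering of $\Phi$, and Lemma \ref{fibre} applies to it.

Order the components of $D$ so that the first contains $x$ and each later one meets an earlier one. Filter $\Aut(D,x)$ by the subgroups acting trivially on the first $j$ components and their normal bundles. Such a subgroup fixes a node of the next component, together with the tangent data there, and so preserves that component. Each successive quotient is therefore a union of components of the automorphism group of a punctured surface with a line bundle, relative to a nonempty boundary. It has contractible components, and its $\pi_0$ embeds in an extension of a bordered mapping class group by a lattice. So $B\Aut(D,x)$ is aspherical of finite dimension.
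\end{proof}

\subsection{Circle actions}

We now pass to the finite cover of $S$ on which all components of $D$, and hence all nodes, are labelled. A \emph{weight system} assigns an integer $t(x,C)$ to each node $x$ and each component $C\ni x$. Writing $n(x,C)$ for the integer of the other branch at $x$, we require:
\begin{enumerate}
\item[(W1)] if $C$ minus its nodes has negative Euler characteristic, then $t(x,C)=0$ and $n(x,C)=n(y,C)$ for all nodes $x,y\in C$;
\item[(W2)] if $C$ is a sphere with exactly two nodes $x,y$, then $t(y,C)=-t(x,C)$ and $n(x,C)-n(y,C)=C^2\,t(x,C)$.
\end{enumerate}
Let $\Lambda$ be the lattice of weight systems. Since $D$ is connected, a weight system is determined by its two values at any one node.

The first Chern classes $t(x,C)\in H^2(S;\Q)$ of the tangent lines satisfy (W2) exactly. They satisfy (W1) modulo nilpotent classes. Indeed, the classes occurring in (W1) are pulled back from the classifying space of hyperbolic marked surfaces with a line bundle of given degree, trivialized at one marked point. That space is aspherical and has finite rational cohomological dimension.

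\begin{lemma}\label{realize}
Let $0\ne\lambda\in\Lambda$. Every component of $S$ contains a point $(X',J,D)$ admitting a circle action that preserves $J$ and $D$, has weights $\lambda$ at the nodes, and preserves a form in class $u'$ taming $J$.
\end{lemma}
\begin{proof}
By (W1) and (W2), the plumbing $J_0$ in Lemma \ref{fibre} can be made from equivariant line bundles with the weights $\lambda$. This gives a holomorphic circle action near $D_v$, nontrivial near each of its fibres. Choose a point of the given component with $J=J_0$ near $D_v$, and let $\pi$ be its fibration. Near the $j$th fibre of $D_v$, the action covers a rotation of the base, of weight $\sigma_j$ say. If a horizontal branch $C$ meets a component of multiplicity $\nu$ of that fibre at $x$, then $\sigma_j=\nu\,t(x,C)$. We extend the action over $\overline{B^\circ}$, preserving $\pi$ and $D_h$.

{\it Case 1: all $\sigma_j$ vanish.} The action rotates the fibres near $D_v$ and fixes $D_h$ there. So $d\le2$, and if $d=2$ the two normal weights are opposite and nonzero. By (W1) and (W2), the normal weight is the same at all nodes of a horizontal component. Hence $D_h$ consists of one or two sections, and the rotations at the various fibres have the same weight. The space of circle actions on a sphere that fix the marked points with this weight is contractible. So the action extends.

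{\it Case 2: some $\sigma_j\ne0$.} By (W1), every horizontal component is a sphere with at most two nodes. So $D_v$ has at most two fibres, and $\overline{B^\circ}$ is a disc or an annulus. In the second case $\sigma_2=-\sigma_1$ by (W2). Thus the rotation extends over $\overline{B^\circ}$, and we must lift it.

Suppose $d\ge3$. The conformal structures of the marked fibres give a section, over the boundary, of a flat bundle of Teichm\"uller spaces. This section is constant along orbits, so its values are fixed by the monodromy. The fixed set of a mapping class is convex, hence connected. We can therefore extend the section so that it remains constant along orbits, and realize it by fibrewise conformal structures. Along an orbit, nearby marked fibres are then canonically isomorphic, which lifts the generating vector field. The return map of the lifted flow is a continuous family of conformal automorphisms of marked spheres. It is the identity on the boundary, hence everywhere.

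Suppose $d\le2$, and reduce the structure group to $\mathrm O(2)$ compatibly with the boundary action. If $D_h$ contains a section, we have to extend a lift of the rotation to the normal line bundle of that section. Over a disc there is no obstruction. Over an annulus, the obstruction vanishes precisely by (W2). If $D_h$ is a connected bisection, then $\sigma_1$ is even, and every $\mathrm O(2)$--connection along the orbits has a reflection as holonomy. So any interpolation of the two boundary connections gives a circle action.

In all cases, choose an invariant $J$ that equals $J_0$ near $D_v$ and makes the fibres and $D_h$ holomorphic. As in Lemma \ref{fibre}, it is tamed and lies in the given component.

By (P1) and (P2), $u'$ is in the interior of the cone spanned by the components of $D$. So there is a small taming class $v$ such that $u'-v$ is a nonnegative combination of these components and is positive on each of them. Inflate along the components in small cyclic steps, using Lemma \ref{inflation}. This follows the segment from $v$ to $u'$ closely and ends at $u'$. Finally, average the resulting taming form.
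\end{proof}

\section{The classifying space and the Lie algebra}\label{s5}

Let $\widetilde X$ be the blow-up of $X$ at one small ball, with exceptional class $E$, and let $\widetilde W$ be its moduli space. By Proposition \ref{blowup}, $\widetilde W\simeq\Xx$. We apply Proposition \ref{dominate} to $\widetilde X$ and $E$.

\subsection{Proof of Theorem \ref{main}}

Let $P\to\widetilde W$ be the bundle of isomorphisms of the sphere $E$ and its complex normal bundle with $(\CP^1,\mathcal O(-1))$. The structure group is equivalent to $\U(2)$, and $P$ corresponds to the frame bundle of $\Xx$. By Proposition \ref{stab}, $BG_p$ is a component of $P$. Such an isomorphism singles out a point of $E$, so Proposition \ref{dominate}(2) applies.

We use coefficients $\mathrm{Hom}(L,\Q/\Z)$, for which cohomology is dual to homology. By (H2), in order to bound $\hd(P)$ it suffices to bound $\hd(S_P)$, where $S_P$ is the pullback of $P$ to a terminal space $S$.

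Let $E'\subset D$ be the proper transform of $E$, and suppose it carries $\kappa\ge1$ nodes. Ordering these nodes and trivializing both tangent lines at each of them gives a principal bundle $\widehat S_P\to S_P$, with compact structure group $\Gamma=T^2\wr\mathfrak S_\kappa$. By Lemma \ref{node}, $\hd(\widehat S_P)\le N$.

Take a compact family in $S_P$. As in Appendix \ref{appB}, perturb $J$ to be integrable near the exceptional curves, without changing it along these curves or along $E'$. Then blow down to $\widetilde X$. This identifies $E'$ with $E$, and its normal bundle with $N_E(-\sum n_ix_i)$, where the $x_i$ are the nodes and the $n_i$ are integers. The point of $P$ identifies $(E,N_E)$ with $(\CP^1,\mathcal O(-1))$. So, on this family, the $\Gamma$--bundle is pulled back from the $2\kappa$--dimensional manifold $Y_0$ of configurations of $\kappa$ points in $\CP^1$ with integer labels.

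The family therefore lifts to the homotopy pullback $S_P\times_{B\Gamma}Y_0$. This space fibres over $Y_0$ with fibre $\widehat S_P$. Every homology class is carried by a compact family, so $\hd(S_P)\le N+2\kappa$.

Thus $\hd(BG_p)$ is finite. Since $BG_p$ has the homotopy type of a countable complex, and countably presented flat modules have projective dimension at most one, its cohomological dimension is finite too. Wall's theorem \cite{Wa} gives a finite dimensional model. \qed

\subsection{Proof of Theorem \ref{quillen}(1)}

One direction is clear. Suppose that $\alpha$ vanishes on all Hamiltonian circle actions. Let $P$ be the pullback of $BG\to W$ to the total space of the universal bundle over $\widetilde W$. The map $H^*(BG;\Q)\to H^*(P;\Q)$ is injective, by fibre integration against the Euler class if $X$ is rational, and against the square of the coupling class if $G=\Ham$.

Multiplication by $\alpha$ is an endomorphism of the coefficient system $Rq_*\Q$. So, by Proposition \ref{dominate} and (H2), it suffices to show that $\alpha$ is nilpotent on $S\times_WBG$ for each terminal $S$. By transfer we may assume that $S$ is labelled. Let $T$ be a component of $S\times_WBG$. All bounds below are independent of this component.

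The fibre $\Symp_h/G$ of $BG\to W$ is a union of aspherical manifolds of dimension at most $2g$, since the flux group is discrete \cite{On}. By Lemma \ref{node}, the $T^2$--bundle $T^x\to T$ of trivializations at a fixed node $x$ is aspherical, with $\hd(T^x)\le N$. Hence $\pi_i(T)=0$ for $i\ge3$, and the Chern classes $t(y,C)$ embed $\pi_2(T)$ in $\Lambda$.

Given $0\neq\lambda\in\Lambda$, take the action from Lemma \ref{realize}. Replace $J$ by an invariant structure, tamed by the same form, that is standard in symplectic neighbourhoods of the last exceptional spheres. Blow down symplectically and equivariantly, and repeat until reaching $X$. We get a symplectic circle action on $X$ in class $u$. It has a fixed point, so it is Hamiltonian \cite{McD1}. Its Borel construction gives a map $BS^1\to T$ representing $\lambda$, whose composite to $BG$ classifies a Hamiltonian circle action.

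Therefore $\pi_2(T)=\Lambda$, and $\alpha$ vanishes along every $\lambda$. It follows that $\alpha$ vanishes on the universal cover $K(\Lambda,2)$ of $T$.

Let $r\le2$ be the rank of $\Lambda$. Choose a basis $t_1,t_2$ for the integral combinations of the two Chern classes at $x$, such that $t_i$ vanishes on $\Lambda$ for $i>r$. These last classes are linear combinations of the relations (W1) and (W2), so they are nilpotent. Let $T'\to T$ be the torus bundle with Chern classes $t_1,\dots,t_r$. The Gysin sequences for $T^x\to T'$ bound the homological dimension of $T'$ for local systems of $\Q$--vector spaces. The fibre of $T'\to B\pi_1(T)$ is rationally acyclic, so $\pi_1(T)$ has rational homological dimension at most some $N'$.

Finally, $\alpha$ has positive filtration in the Serre spectral sequence of $K(\Lambda,2)\to T\to B\pi_1(T)$. So $\alpha^{N'+1}=0$ on $T$. \qed

\subsection{Proof of Theorem \ref{quillen}(2),(3) and Theorem \ref{lie}}

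The rational Leray--Hirsch theorem holds for the universal bundle $\Xx_G\to BG$. For $G=\Ham$ this is due to Lalonde and McDuff \cite{LM}. For rational $X$, the Euler class transfer shows that all classes in $H^2(X)$ extend, and they generate $H^*(X;\Q)$. So the vertical classes $c_1^3$ and $c_2^2$ lie in the ideal generated by finitely many classes of positive degree from $BG$. Let $\kappa_1,\dots,\kappa_s$ be the squares of those of even degree. Then $c_1$ and $c_2$ are nilpotent modulo the $\kappa_j$. Let $Q$ be the homotopy fibre of
\[(\kappa_j):BG\longrightarrow\prod_jK(\Q,\deg\kappa_j).\]

The frame bundle of $\Xx_G$ fibres over $BG_p$ with fibre $\Symp_h/G$, so it has finite homological dimension by Theorem \ref{main}. The frame bundle of the pullback $\Xx_Q$ fibres over it, with fibre a product of rational odd spheres. Its rational cohomology is therefore bounded in degree. It is built from $\Xx_Q$ by two sphere bundles, with the nilpotent Euler classes $c_2$ and $c_1$. By the Gysin sequences, the rational cohomology of $\Xx_Q$ is bounded, and hence so is that of $Q$.

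If there is no circle action, the $\kappa_j$ are nilpotent by part (1). The Gysin sequences for $Q\to BG$ then give part (2).

For part (3), recall that there are only finitely many conjugacy classes of maximal tori $T_i$ \cite{Pi}, and that $\Symp_h$ has finite index in $\Symp$. By part (1), the ring modulo nilpotents embeds in the finite product $\prod_iH^*(BT_i;\Q)$. The weights of $T_i$ at a fixed point span its character space, and they are nilpotent modulo the $\kappa_j$. So this product is a finite module over $\Q[\kappa_1,\dots,\kappa_s]$. Part (3) follows.

For Theorem \ref{lie}, take $G=\Ham$. Then $Q$ is simply connected, and the map $\pi_*(\Omega Q)\otimes\Q\to\pi_*$ has finite dimensional abelian kernel and finite dimensional cokernel. If some $\pi_i$ is infinite dimensional, there is nothing more to prove. Otherwise $Q$ is rationally a finite complex. For such a complex, the homotopy Lie algebra is finite dimensional or grows exponentially, and its radical is finite dimensional \cite[Part VI]{FHT}. Both properties pass to $\pi_*$. \qed

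\subsection{Proof of Corollary \ref{balls}}

For one ball the embedding space is equivalent to the frame bundle \cite{AKP1}. For $n\ge2$ balls, let $\widetilde X$ now be the blow-up of $\CP^2$ at the given balls. Let $\tilde u$ be its class and $\Sigma$ the set of its $n$ exceptional classes.

In $\widetilde W$, and in each further blow-up, restrict to the set where no cycle representing a class of $\Sigma$ has two components of positive $\tilde u$--area, counted with multiplicity. These sets are $C^0$--open by Gromov compactness, and they correspond to each other under blowing up. In $\widetilde W$ the condition says that the classes of $\Sigma$ are represented by spheres.

The proof of Theorem \ref{main} applies over these open sets, with $E\in\Sigma$. It shows that the bundle $P$ is finite dimensional. By Proposition \ref{stab} and \cite[Section 2]{LP}, the base of $P$ classifies the stabilizer of the unparametrized balls in $\Symp(\CP^2)\simeq\mathrm{PU}(3)$. The embedding space is connected \cite{McD2}. Up to homotopy, it is therefore an iterated bundle over a component of $P$, with fibres $\U(2)^{n-1}$ and $\mathrm{PU}(3)$. \qed

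\appendix

\section{Inflation in families}\label{appA}

We use the inflation lemma of Lalonde, McDuff and Buse in the following form.

\begin{lemma}[{\cite[Lemma 1.1]{CPP}}]\label{inflation}
If $J$ is tamed by a form in class $v$ and $C$ is an embedded curve, then $J$ is tamed by a form in class $v+tC$ for every $t\ge0$ such that $(v+tC)\cdot C>0$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{stab}]
We adapt McDuff's argument \cite{McD2}. Since $W^t$ is open, it suffices to perturb a family $J_b$, parametrized by a disc of dimension $m$, into $W^t$. Choose large classes $A_1,\dots,A_s$ as in Lemma \ref{index} whose positive span contains $u$ in its interior.

Let $A$ be one of them, put $n=I(A)/2$, and fix $r$ with $2r>m$. Choose $r$ disjoint sets of $n$ points. Perturb the family so that all moduli spaces of tuples of distinct curves through these points are regular. By \eqref{gr} and compactness, each $J_b$ has a cycle in class $A$ through each of the $r$ sets.

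Suppose that, for some $b$, none of these $r$ cycles is a single embedded curve. Consider the distinct components that contain at least one of the $rn$ points. By Lemma \ref{index}, their total index is at most $r(2n-2)$. They belong to a regular moduli space of dimension at most $m+r(2n-2)-2rn<0$, which is impossible.

So every $J_b$ has an embedded curve in each class $A_l$, and these have positive square. If $v$ is a sufficiently small taming class, then $u-v$ is a positive combination of the $A_l$. By Lemma \ref{inflation}, $J_b$ is tamed by a form in class $u$.
\end{proof}

\section{Locally integrable structures}\label{appB}

\begin{proof}[Proof of Proposition \ref{blowup}]
The idea that small balls behave like points goes back to \cite{LP}; here we need it locally in $J$. Besides the $C^\infty$ topology, give $W$ and $W'=W(X',u')$ the \emph{weak topology}, in which the smooth structures $J$ converge in $C^{1/2}$.

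Gromov compactness holds in this topology \cite{IS}, so the spaces of cycles remain proper. Local intersection numbers remain upper semicontinuous. So do multiplicities: a multiplicity is the intersection number with a suitable small holomorphic disc through the point, and that disc persists under $C^{1/2}$--small perturbations. Hence all the loci in the statement are locally closed in the spaces of cycles for the weak topology as well. Compact families can be approximated by $C^\infty$--continuous ones, so (H4) shows that the two topologies give the same groups $h^*$.

Let $\Kk$ be the space, with the $C^\infty$ topology, of the following data: a point of $W$; $k$ disjoint holomorphic embeddings of the closed unit ball, each modulo $\U(2)$; and an embedding in Hilbert space of the blow-up at their centres. Blowing up or down at points near which $J$ is integrable preserves tameness. It also respects deformation classes, because exceptional spheres persist along generic paths. So, by Lemma \ref{small}, there are maps
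\[\Cc_k\longleftarrow\Kk\longrightarrow W'.\]
Seen from $W'$, the balls become holomorphic tubular neighbourhoods of the spheres $e_j$, modelled on $\mathcal O(-1)$.

We claim that both maps satisfy (H4), for the weak topologies on their targets. Take a disc in an open set $O$, with a lift to $\Kk$ over its boundary. We may assume that it is $C^\infty$--continuous. The smooth charts that are complex linear at the point, respectively along the sphere, form a space equivalent to $\U(2)$. So the given charts modulo $\U(2)$ extend over the disc as smooth charts of this kind. The auxiliary embeddings form a contractible space, and they extend too.

In these charts $J$ differs from the standard structure by $O(\rho)$, where $\rho$ is the distance to the point or to the sphere. Interpolate to the standard structure within a radius $\rho_0$. This changes $J$ by $O(\rho_0^{1/2})$ in $C^{1/2}$, and does not change it over the boundary of the disc. For small $\rho_0$ we stay in $O$. After shrinking the charts we obtain a lift, which proves the claim.

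In particular, $\Cc_k\simeq W'$. Over $\Kk$, proper transform is a bijection between the pullbacks of the two spaces in the statement. It is a homeomorphism: a limit of proper transforms can only differ from the proper transform of the limit by multiples of the $e_j$, and the prescribed classes exclude this. Now (H4) identifies the groups computed over $\Cc_k$ and over $W'$. By (H2), passing from $\Cc_k$ to $W$ only shifts degrees.
\end{proof}

\begin{lemma}\label{standard}
Let $J_0$ be a complex structure near $D_v$ for which $D$ is holomorphic, with the given orientations. Every compact family in $\jj(D)_{h\Dd_v}$ can be deformed to one with $J=J_0$ near $D_v$.
\end{lemma}
\begin{proof}
The family is trivialized near $D_v$. Choose taming forms $\om_b$. At a node, the complex structures preserving the two oriented branches form a contractible orbit of $\mathrm{GL}_2^+\times\mathrm{GL}_2^+$. So, after moving $(J_b,\om_b)$ by an isotopy that preserves $D$, we have $J_b=J_0$ at the nodes. Then $\om_b$ tames $J_0$ near the nodes.

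Along a vertical component $V$, fix a $J_0$--complex complement $\nu$ of $TV$. The $\om_b$--orthogonal complement is the graph of a map $s:\nu\to TV$. The form $\om_b$ tames $J_0$ at a point of $V$ exactly when the antilinear part of $s$ is smaller than a bound determined by the induced area forms on $TV$ and $TX'/TV$. This is a convex condition, and it holds for $s=0$.

Cut $s$ off to zero outside small neighbourhoods of the nodes. This change is realized by an isotopy that fixes $V$, is a shear along it, and is supported away from the other components of $D$. Afterwards $\om_b$ tames $J_0$ along $D_v$, hence near $D_v$. The $\om_b$--tamed structures preserving $D$ form a contractible space, within which we deform $J_b$ to equal $J_0$ near $D_v$.
\end{proof}

\end{document}
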